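\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}

\title{A Continuum of Half-space KPZ Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study half-space exponential last passage percolation with i.i.d.\ diagonal weights of general law, and show that the known half-space directed landscapes are not its only scaling limits. We construct a constant $c_*\in(0,\infty)$ and a family $\cM^c$, $0<c\le c_*$, of distinct half-space landscapes, each invariant under KPZ scaling. Suppose the diagonal weights have tail $16c\,t^{-3}$. For $c>c_*$ there is no unbound phase. For $c<c_*$ the model converges to $\cM^c$ everywhere below the depinning point, and not at it. Each $\cM^c$ has a self-similar stationary measure outside the Barraquand--Corwin family. We also show that depinning from a wall of finite variance can be a transition of infinite order.
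\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A wall changes the fluctuations of a model in the Kardar--Parisi--Zhang (KPZ) class. Kardar \cite{Kar} predicted that a directed polymer unbinds from an attractive wall at a positive strength of attraction. Baik and Rains \cite{BR1,BR2} proved this for solvable models of last passage percolation (LPP) and found the limit laws. The full scaling limits are now known too: the half-space KPZ fixed point was constructed by Zhang \cite{Zha}, and the half-space directed landscape $\cL^\rho$, $\rho\in\R\cup\{-\infty\}$, by Dauvergne and Zhang \cite{DZ}. See also \cite{Che}.

In all of these limits the wall acts through the single parameter $\rho$. This paper asks whether a microscopic wall can act in any other way. It can, and we determine all the ways in which an i.i.d.\ wall does so in the interior of the unbound phase.

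\smallskip
\noindent\textbf{Half-space LPP.}
We maximize the weight of up-right paths in $\{(i,j):j\le i\}$. The weights below the diagonal are i.i.d.\ exponential. The weights on the diagonal, which we call the wall, are i.i.d.\ with an arbitrary law. The wall is \emph{bound} if it raises the time constant, and \emph{unbound} otherwise. We use an exponential bulk because convergence to the landscape is available for it.

\smallskip
\noindent\textbf{Fluctuation regimes.}
For an exponential wall of rate $\alpha$, the diagonal passage time has \cite{BBCS}
\begin{itemize}
\item GSE Tracy--Widom fluctuations for $\alpha>1/2$, where the field converges to $\cL^{-\infty}$;
\item GOE Tracy--Widom fluctuations for $\alpha=1/2$, where it converges to $\cL^0$;
\item Gaussian fluctuations for $\alpha<1/2$, where the wall is bound.
\end{itemize}
Among the landscapes $\cL^\rho$, only $\cL^{-\infty}$ and $\cL^0$ are scale invariant. For non-solvable models, the closest work known to us is that of Ginsburg \cite{Gin}, who proved Gaussian fluctuations in the bound phase for weights with exponential moments.

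\smallskip
\noindent\textbf{Half-space stationary models.}
Barraquand and Corwin \cite{BC} found a two-parameter family of stationary measures for the solvable walls. Das, Sorensen and Yang \cite{DSY} proved that it contains all extremal ones for geometric LPP. Occelli and Zeng \cite{OZ}, following \cite{BFO}, computed the limiting diagonal distribution for this family. Every profile in its scaling limit dominates a Brownian motion with drift, and so has a Gaussian lower tail. The stationary profiles constructed below have polynomial lower tails.

\smallskip
\noindent\textbf{Goals and methods.}
A wall with tail of order $t^{-3}$ has, among $N$ sites, a few weights of the KPZ size $N^{1/3}$. The natural candidate for its limit is $\cL^{-\infty}$ with a Poisson process of rewards added on the wall. There are two difficulties. The rewards occur on every scale, so the candidate may be infinite. Also, the smaller wall weights have a total of order $N$, and one has to show that they contribute $o(N^{1/3})$ however close the wall is to depinning.

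We treat both with one estimate. Suppose a geodesic touches the wall at times separated by gaps $\tau_i$. If each piece is offered an independent alternative route, the passage time increases by order $\sum\tau_i^{1/3}$. When the enlarged model is still unbound, this sum must be $O(N^{1/3})$. The sum dominates the $\frac13$-dimensional size of the contact set \emph{added over all dyadic scales}. The contact set is therefore small on most scales, and this gives a contraction. The alternatives come first from a second half-plane, and then from a sprinkling of heavy-tailed weights.

Several ingredients have precedents. Collecting gains from local reroutings on many scales goes back to the work of Basu, Sidoravicius and Sly on the slow bond \cite{BSS}. Poisson limits of heavy-tailed LPP appear in \cite{HM,BT}, in regimes where no KPZ limit survives. A deformed Tracy--Widom law at a marginal tail exponent was found for Wigner matrices in \cite{Dia}. Lemma~\ref{lem:animal} is a bound of greedy lattice animal type \cite{CGGK}, proved with a recursion like that of \cite{DR}. The moment bound \eqref{eq:HJ} is Hoffmann-J{\o}rgensen's argument \cite{HJ}. A line of fixed points ending at a critical coupling is familiar from wetting with inverse-square potentials \cite{LN}.

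\subsection{Main results}\leavevmode

\noindent\textbf{New fixed points.}
The decorated landscape $\cM^c$ is finite exactly for $c\le c_*$. It is then scale invariant, and different values of $c$ give different laws (Theorem~\ref{thm:fixed}).

\smallskip
\noindent\textbf{KPZ scaling limit.}
Every wall with tail constant $c<c_*$ converges to $\cM^c$ throughout its unbound phase, the critical point excepted (Theorem~\ref{thm:attract}). Without any assumption on the tail, all limits in the interior of the unbound phase are Poisson decorations of $\cL^{-\infty}$ (Theorem~\ref{thm:complete}).

\smallskip
\noindent\textbf{Stationary measures and the order of the transition.}
Each $\cM^c$ has a new self-similar stationary measure (Theorem~\ref{thm:stat}). The depinning transition, which is quadratic for solvable walls, can be arbitrarily flat (Corollary~\ref{cor:flat}).

\smallskip
We do not compute $c_*$, and we do not treat lattice walls with $c=c_*$. At the critical point we do not identify the limit. In particular, we do not settle whether every light-tailed wall has GOE fluctuations there.

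\subsection{Organization of the paper}
Section~\ref{sec:main} states the results. Section~\ref{sec:hard} collects estimates for the model with no wall weights. Section~\ref{sec:exist} proves Theorem~\ref{thm:fixed}. Section~\ref{sec:small} removes the small wall weights and proves Theorem~\ref{thm:complete}. Section~\ref{sec:crit} proves Theorem~\ref{thm:attract} and Corollary~\ref{cor:flat}. Section~\ref{sec:stat} proves Theorem~\ref{thm:stat}.

\section{Main results}\label{sec:main}

Let $\mathbb H=\{(i,j)\in\Z^2:j\le i\}$, and let $\omega_{i,j}$, $i>j$, be i.i.d.\ $\mathrm{Exp}(1)$. A \emph{wall} is an i.i.d.\ sequence $w=(w_i)_{i\in\Z}$ of nonnegative integrable random variables, independent of $\omega$. The weight $w_i$ sits at $(i,i)$. When several walls appear together, they are jointly i.i.d.\ in $i$.

For $u\le v$ in $\mathbb H$, let $G_w(u;v)$ be the largest weight of an up-right path in $\mathbb H$ from $u$ to $v$, the weight at $u$ not being counted. We write $G_w(a,b)=G_w((a,a);(b,b))$ and $L=G_0$. By superadditivity,
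\[
g(w):=\lim_{N\to\infty}\frac{\E G_w(0,N)}N=\sup_{N}\frac{\E G_w(0,N)}N\ \ge\ g(0)=4 .
\]
The function $g$ is nondecreasing and convex, and $|g(w)-g(w')|\le\E|w_0-w_0'|$. The wall is \emph{unbound} if $g(w)=4$, that is, if $\E G_w(0,N)\le4N$ for all $N$. It has \emph{tail constant} $c\ge0$ if $t^3\Pb(w_0>t)\to16c$ as $t\to\infty$.

Put $\sigma_N=(16N)^{1/3}$ and $(x,s)_N=(\lfloor Ns+2^{5/3}N^{2/3}x\rfloor,\lfloor Ns\rfloor)$. For $x,y\ge0$ and $s<t$, define
\[
\cG^N_w(x,s;y,t)=\sigma_N^{-1}\Big[G_w\big((x,s)_N;(y,t)_N\big)-4N(t-s)-2^{8/3}N^{2/3}(y-x)\Big].
\]
Our limits jump at random times. We therefore write $\cG^N_w\Rightarrow\cM$ for joint convergence in law at any finitely many pairs of times $s<t$, locally uniformly in $(x,y)$.

We abbreviate $\cL=\cL^{-\infty}$. Let $\Pi$ be a measure on $(0,\infty)$ with $\Pi(z,\infty)<\infty$ for all $z>0$. Let $\cP$ be a Poisson process on $\R\times(0,\infty)$ with intensity $dt\otimes\Pi$, independent of $\cL$. Define
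\begin{equation}\label{eq:M}
\cM^\Pi(x,s;y,t)=\sup\Big\{\sum_{i=0}^k\cL(p_i;p_{i+1})+\sum_{i=1}^kz_i\Big\}.
\end{equation}
The supremum is over $k\ge0$ and atoms $(t_i,z_i)$ of $\cP$ with $s<t_1<\dots<t_k<t$. Here $p_0=(x,s)$, $p_i=(0,t_i)$ for $1\le i\le k$, and $p_{k+1}=(y,t)$. Let $\Pi_c(z,\infty)=cz^{-3}$, and set
\[
\cM^c=\cM^{\Pi_c},\qquad \fm(c)=\E\cM^c(0,0;0,1)\in(-\infty,\infty],\qquad c_*=\sup\{c\ge0:\fm(c)\le0\}.
\]

\begin{thm}[New fixed points]\label{thm:fixed}
We have $0<c_*<\infty$, and the following hold.
\begin{enumerate}
\item[(a)] If $c>c_*$, then almost surely $\cM^c\equiv+\infty$. If $c\le c_*$, then $\fm(c)\le0$, and almost surely $\cM^c-\cL$ is bounded when $s,t$ range over a bounded interval.
\item[(b)] For $c\le c_*$, the field $\cM^c$ is stationary in time and has independent time increments. For each $q>0$,
\begin{equation}\label{eq:scale}
\cM^c(x,s;y,t)\stackrel{(d)}=q^{-1}\cM^c(q^2x,q^3s;q^2y,q^3t)
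\end{equation}
as fields. For each fixed $r$, almost surely, for all $x,y\ge0$ and $s<r<t$,
\begin{equation}\label{eq:comp}
\cM^c(x,s;y,t)=\sup_{x'\ge0}\big\{\cM^c(x,s;x',r)+\cM^c(x',r;y,t)\big\}.
\end{equation}
\item[(c)] The distribution functions $F_c$ of $\cM^c(0,0;0,1)$, $0\le c\le c_*$, are distinct, and
\[
\liminf_{x\to\infty}x^3(1-F_c(x))\ge c .
\]
In particular, for $c>0$ the field $\cM^c$ is none of the $\cL^\rho$.
\end{enumerate}
\end{thm}

\begin{thm}[Domains of attraction]\label{thm:attract}
Let $\xi_i$ be i.i.d.\ real random variables with $t^3\Pb(\xi_0>t)\to16c$. Put $w^\theta=(\theta+\xi)_+$ and $\theta_c=\sup\{\theta\in\R:w^\theta\text{ is unbound}\}$.
\begin{enumerate}
\item[(a)] If $c>c_*$, then $w^\theta$ is bound for every $\theta$.
\item[(b)] If $c<c_*$, then $\theta_c$ is finite, and $\cG^N_{w^\theta}\Rightarrow\cM^c$ for every $\theta<\theta_c$.
\item[(c)] If $c<c_*$ and $\theta=\theta_c$, then $\cG^N_{w^\theta}(0,0;0,1)$ is bounded in $L^2$ and does not converge in law to $F_c$. Every limit point stochastically dominates $F_c$. For $c>0$, no limit point is a Tracy--Widom law.
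\end{enumerate}
\end{thm}

The case $c=0$ is allowed, and then $\cM^0=\cL^{-\infty}$.

\begin{thm}[All limits in the unbound phase]\label{thm:complete}
Let $w$ be any wall such that $(1+\varepsilon)w$ is unbound for some $\varepsilon>0$. Every sequence $N\to\infty$ has a subsequence along which $N\Pb(w_0/\sigma_N\in\cdot)$ converges vaguely on $(0,\infty)$ to a measure $\Pi$. It satisfies $\sup_zz^3\Pi(z,\infty)<\infty$, and $\cG^N_w\Rightarrow\cM^\Pi$ along that subsequence.
\end{thm}

\begin{thm}[Stationary measures]\label{thm:stat}
Let $0<c\le c_*$. The limit
\[
H(x)=\lim_{T\to\infty}\big[\cM^c(0,-T;x,0)-\cM^c(0,-T;0,0)\big],\qquad x\ge0,
\]
taken along integers, exists and is finite almost surely. Put $h(x,t)=\sup_{y\ge0}\{H(y)+\cM^c(y,0;x,t)\}$. For all $t,q>0$, the processes $h(\cdot,t)-h(0,t)$ and $q^{-1}H(q^2\cdot)$ have the same finite-dimensional distributions as $H$. Moreover $\Pb(H(1)\le-y)\ge\frac c2y^{-4}$ for all large $y$.
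\end{thm}

\begin{cor}[Transitions of infinite order]\label{cor:flat}
Let $\varphi:(0,1]\to(0,1]$ be nondecreasing. There is a wall $w$ of finite variance such that $\theta w$ is bound exactly for $\theta>1$, and
\[
0<g(\theta w)-4\le\varphi(\theta-1)\qquad\text{for }1<\theta\le2 .
\]
\end{cor}

\section{Estimates for the hard wall}\label{sec:hard}

The letter $C$ denotes an absolute constant, unless a dependence is indicated. The next proposition contains everything that we use from exact solvability.

\begin{prop}\label{prop:input}\leavevmode
\begin{enumerate}
\item[(i)] {\rm\cite[Theorems 1.1 and 1.6, Proposition 1.7]{DZ}} The field $\cG^N_0$ converges in law to $\cL$, uniformly on compact subsets of $\{x,y\ge0,\ s<t\}$. The limit is continuous, is stationary in time and has independent time increments. It satisfies \eqref{eq:scale}, and it satisfies \eqref{eq:comp} for all $r$ simultaneously. Almost surely, $\cL(x,s;y,t)+(x-y)^2/(t-s)$ is bounded on bounded sets. For every $\rho$, the variable $\cL^\rho(0,0;0,1)$ has all moments.
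\item[(ii)] {\rm\cite[Theorem 1.12]{DZ}} $\|L(0,N)-4N\|_6\le CN^{1/3}$ for all $N\ge1$.
\item[(iii)] {\rm\cite{BBCS}} $(L(0,N)-4N)/\sigma_N$ converges to the GSE Tracy--Widom law. Since this law and the weights are unbounded above, $\kappa_0:=\inf_{\tau\ge1}\Pb(L(0,\tau)\ge4\tau+\tau^{1/3})>0$.
\item[(iv)] {\rm\cite{Ros}} Full-plane LPP with $\mathrm{Exp}(1)$ weights has time constant $4$ in the diagonal direction.
\end{enumerate}
\end{prop}

The cited results in (i)--(iii) concern exponential walls, and they apply to $L$ for the following reason. When the wall is zero, a path loses nothing by replacing an interior vertex $(s,s)$ with $(s+1,s-1)$. Hence $L$ is, up to the endpoints, the passage time in $\{i>j\}$. That is a translate of the model with an $\mathrm{Exp}(1)$ wall. Part (ii) follows by integrating the cited tail bounds, with trivial bounds for the far tails.

For an integer interval $I=[l,l']$, put
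\[
R(I)=\max_{l\le a\le b\le l'}\big(4(b-a)-L(a,b)\big)\ge0 .
\]

\begin{lem}\label{lem:R}
We have $\|R(I)\|_6\le C(l'-l)^{1/3}$. For every wall $w$ and all $a\le b$ in $I$,
\begin{equation}\label{eq:apriori}
G_w(a,b)-L(a,b)\le G_w(l,l')-4(l'-l)+3R(I).
\end{equation}
If $w$ is unbound, then for all $N\ge1$ and $x>0$,
\begin{equation}\label{eq:weak3}
\Pb\big(G_w(0,N)-4N>xN^{1/3}\big)\le Cx^{-3}.
\end{equation}
In particular, $\Pb(w_0>t)\le Ct^{-3}$.
\end{lem}

\begin{proof}
A subinterval of $[0,2^K]$ is a union of dyadic intervals, with at most two of each length. By superadditivity and Proposition~\ref{prop:input}(ii),
\[
\|R([0,2^K])\|_6\le C\sum_{k\le K}2^{(K-k)/6}2^{k/3}\le C2^{K/3}.
\]
Inequality \eqref{eq:apriori} follows from $G_w(l,l')\ge L(l,a)+G_w(a,b)+L(b,l')$. The same inequality gives, for $M\ge1$,
\[
\max_{i\le M}\big(G_w((i-1)N,iN)-4N\big)_+\le G_w(0,MN)-4MN+2R([0,MN]).
\]
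If $w$ is unbound, the right side has mean at most $C(MN)^{1/3}$. Let $p>0$ be the probability in \eqref{eq:weak3}, and take $M=\lceil1/p\rceil$. The terms on the left are independent, so $(1-e^{-1})x\le C(2/p)^{1/3}$. This is \eqref{eq:weak3}. The last claim is the case $N=1$.
\end{proof}

We write $\Pi^\delta$ for the restriction of $\Pi$ to $(\delta,\infty)$. In the natural coupling, $\cM^{\Pi^\delta}\uparrow\cM^\Pi$ as $\delta\downarrow0$.

\begin{lem}[Finitely many wall weights]\label{lem:coarse}
Let $\delta>0$, and let $v^N$ be walls with values in $\{0\}\cup(\delta\sigma_N,\infty)$. Suppose that, along some sequence of $N$, the quantity $z^3N\Pb(v^N_0>z\sigma_N)$ is bounded uniformly in $z$ and $N$, and that $N\Pb(v_0^N>z\sigma_N)\to\Pi(z,\infty)$ at all continuity points $z>0$. Then
\[
\cG^N_{v^N}\Rightarrow\cM^\Pi\qquad\text{and}\qquad\E\cG^N_{v^N}(0,0;0,1)\to\E\cM^\Pi(0,0;0,1).
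\]
The convergence holds jointly for finitely many truncations of $v^N$ at continuity points.
\end{lem}

\begin{proof}
Cut a path at the diagonal sites where $v^N>0$. This writes $G_{v^N}$ as a maximum of the form \eqref{eq:M}, with $L$ in place of $\cL$. The points $(s/N,v^N_s/\sigma_N)$ with $v^N_s>0$ are independent of $\omega$ and converge in law to $\cP$. In a bounded time window $\cP$ has finitely many atoms. Almost surely their times differ from each other and from any prescribed times. In a Skorokhod coupling we thus have a maximum of finitely many terms, each converging locally uniformly by Proposition~\ref{prop:input}(i).

For the expectation, note that $|G_{v^N}(0,N)-4N|\le|L(0,N)-4N|+\sum_{s=1}^Nv^N_s$. After division by $\sigma_N$, the right side is bounded in $L^2$.
\end{proof}

\begin{lem}\label{lem:nec}
If some wall with tail constant $c$ is unbound, then $\fm(c)\le0$.
\end{lem}

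\begin{proof}
Let $w$ be such a wall. Lemma~\ref{lem:coarse}, applied to $w\Id_{\{w>\delta\sigma_N\}}\le w$, gives $\E\cM^{\Pi_c^\delta}(0,0;0,1)\le0$. Let $\delta\downarrow0$.
\end{proof}

\section{Existence of the new fixed points}\label{sec:exist}

Let $N=2^K$. For $0\le j\le K$, a \emph{block of level $j$} is a set $\{l+1,\dots,l+2^j\}\subset[1,N]$ with $2^j\mid l$. For a random set $T\subset[1,N]$, let $V_j(T)$ be the number of blocks of level $j$ that meet $T$, and put
\[
q_j(T)=2^{j/3}\big(1+\E V_j(T)\big).
\]
For $S=\{s_0<\dots<s_r\}$, put $\tau_i=s_i-s_{i-1}$ and $W(S)=\sum_{i=1}^r\tau_i^{1/3}$. The \emph{contact set} of a path is the set of $s$ such that the path visits $(s,s)$.

\subsection{Two lemmas on sparse sets}

\begin{lem}\label{lem:cover}
For every random $S\subset[1,N]$, we have $\sum_{j=0}^Kq_j(S)\le C(N^{1/3}+\E W(S))$.
\end{lem}

\begin{proof}
View the blocks as real intervals $(l,l+2^j]$. Those that meet $S$ lie in the $2^j$-neighbourhood of $S$, whose length is at most $2^{j+1}+\sum_i\min(\tau_i,2^{j+1})$. Hence $V_j(S)\le2+2\sum_i\min(1,\tau_i2^{-j})$. Now use $\sum_{j\ge0}2^{j/3}\min(1,\tau2^{-j})\le C\tau^{1/3}$.
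\end{proof}

\begin{lem}\label{lem:animal}
Let $Y_B\ge0$ be independent random variables indexed by the blocks of level $k$, with $\|Y_B\|_6\le y2^{k/3}$. For every random set $T\subset[1,N]$, which may depend on these variables,
\[
\E\sum_{B\cap T\ne\emptyset}Y_B\le2y\sum_{j=k}^K2^{-(j-k)/12}q_j(T).
\]
\end{lem}

\begin{proof}
For blocks of level $k$, put $U_B=Y_B/(y2^{k/3})$. For a block $B$ of level $j>k$, with halves $B'$ and $B''$, put
\[
U_B=(U_{B'}+U_{B''}-t_j)_+,\qquad t_j=2\cdot2^{(j-k)/4}.
\]
Induction over the levels shows that, for every set $T$,
\begin{equation}\label{eq:tree}
\frac1{y2^{k/3}}\sum_{B\cap T\neq\emptyset}Y_B\le U_{[1,N]}+\sum_{j=k+1}^Kt_jV_j(T).
\end{equation}
For $x,x',t\ge0$, we have
\[
(x+x'-t)_+^6\le x^6+x'^6+32\big(x^6\Id_{\{x'>t\}}+x'^6\Id_{\{x>t\}}\big).
\]
Indeed, the left side is at most $x^6$ if $x'\le t$, at most $x'^6$ if $x\le t$, and always at most $32(x^6+x'^6)$. Let $u_j$ be the maximum of $\E U_B^6$ over the blocks of level $j$. Independence and Markov's inequality give
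\[
u_j\le u_{j-1}\big(2+64\,u_{j-1}t_j^{-6}\big).
\]
Since $u_k\le1$ and $2+2^{-3/2}<2^{3/2}$, induction gives $u_j\le2^{3(j-k)/2}$. Therefore $\E U_{[1,N]}\le2^{(K-k)/4}$. Take expectations in \eqref{eq:tree}, and use $2^{k/3}2^{(j-k)/4}=2^{j/3}2^{-(j-k)/12}$.
\end{proof}

\subsection{A heavy-tailed wall that is unbound}

From now on $\zeta$ is a wall with $\Pb(\zeta_0>t)=t^{-3}$ for $t\ge1$, independent of everything else. The wall $\eta\zeta$ has tail constant $\eta^3/16$.

\begin{prop}\label{prop:twopage}
There is $\eta_1\in(0,1]$ such that $\eta_1\zeta$ is unbound.
\end{prop}

\begin{proof}
Let $w=\eta\zeta$ and $N=2^K$. Let $S=\{1=s_0<\dots<s_r=N\}$ be the contact set of a geodesic for $G_w(1,N)$. Put $L_i=L(s_{i-1},s_i)$, $D=\sum_{i\ge1}w_{s_i}$ and $R=R([1,N])$. Then
\begin{equation}\label{eq:LiD}
4(N-1)-R\le L(1,N)\le G_w(1,N)\le\sum_iL_i+D .
\end{equation}

Place fresh independent $\mathrm{Exp}(1)$ weights above the diagonal, and let $L'$ be the mirror image of $L$ defined from them. Let $L''$ be the passage time from $(1,1)$ to $(N,N)$ in the whole plane, with zero weights on the diagonal. Proposition~\ref{prop:input}(iv) and superadditivity give $\E L''\le4(N-1)$. On the other hand, $L''\ge\sum_i\max(L_i,L'(s_{i-1},s_i))$. By Proposition~\ref{prop:input}(iii), the conditional mean of the $i$-th term given $(\omega,w)$ is at least
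\[
L_i+\kappa_0\big(4\tau_i+\tau_i^{1/3}-L_i\big)_+\ge(1-\kappa_0)L_i+\kappa_0\big(4\tau_i+\tau_i^{1/3}\big).
\]
Summing over $i$ and using \eqref{eq:LiD}, we get
\begin{equation}\label{eq:WD}
\kappa_0\E W(S)\le\E R+\E D .
\end{equation}

We now bound $D$. Say that $\zeta_s$ has class $k$ if $2^{k/3}\le\zeta_s<2^{(k+1)/3}$. The weights in $[1,N]$ of class larger than $K$ have total mean at most $CN^{1/3}$. For a block $B$ of level $k\le K$, let $Y_B$ be the sum of the $\zeta_s$ of class $k$ with $s\in B$. The number of terms is binomial with mean at most one, so $\|Y_B\|_6\le C2^{k/3}$. Apply Lemma~\ref{lem:animal} for each $k$, sum over $k$, and use Lemma~\ref{lem:cover}. This gives
\[
\E D\le C\eta\big(N^{1/3}+\E W(S)\big).
\]
For small $\eta$, this and \eqref{eq:WD} imply $\E D\le CN^{1/3}$. Since $\sum_iL_i\le L(1,N)$, we conclude from \eqref{eq:LiD} that $\E G_w(1,N)\le4N+CN^{1/3}$. Hence $g(w)=4$.
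\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Proposition~\ref{prop:twopage} and Lemma~\ref{lem:nec} give $c_*\ge\eta_1^3/16$. For $c>0$, let $(t^*,z^*)$ be the highest atom of $\cP$ with $0<t^*<1$. Then
\begin{equation}\label{eq:oneatom}
\cM^c(0,0;0,1)\ge X+z^*,\qquad X=\cL(0,0;0,t^*)+\cL(0,t^*;0,1).
\end{equation}
The variable $X$ is integrable and independent of $z^*$, and its law does not depend on $c$. Also $\Pb(z^*\le z)=e^{-cz^{-3}}$. Thus $\fm(c)\ge\E X+\Gamma(2/3)c^{1/3}$, and $c_*<\infty$.

The properties in (b) follow from \eqref{eq:M} and those of $\cL$. For \eqref{eq:scale}, note that the map $(t,z)\mapsto(q^{-3}t,q^{-1}z)$ preserves $dt\otimes\Pi_c$. For \eqref{eq:comp}, note that almost surely no atom has time $r$. These arguments apply for every $c$, with values in $(-\infty,\infty]$. So does the triangle inequality $\cM^c(p;p'')\ge\cM^c(p;p')+\cM^c(p';p'')$.

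Let $c>c_*$. By the triangle inequality and scaling, $\cM^c(0,0;0,1)$ stochastically dominates $M^{-1/3}$ times a sum of $M$ independent copies of itself. These have mean $\fm(c)>0$. Letting $M\to\infty$ shows that $\cM^c(0,0;0,1)=\infty$ almost surely. The same holds for all rational times on the wall, and then for all endpoints by the triangle inequality.

Couple the Poisson processes so that they increase with $c$. Monotone convergence gives $\fm(c_*)\le0$. Now let $c\le c_*$, and consider a chain in \eqref{eq:M} with $k\ge1$ and $s,t\in[-T,T]$. Let $\Omega$ be its value from $p_1$ to $p_k$, including $z_1$ and $z_k$. By the triangle inequality for $\cL$, the chain exceeds $\cL(p_0;p_{k+1})$ by at most $\Omega-\cL(p_1;p_k)$, where the last term is read as zero if $k=1$. Moreover,
\[
\Omega\le\cM^c(0,-T-1;0,T+1)-\cL(0,-T-1;p_1)-\cL(p_k;0,T+1).
\]
Proposition~\ref{prop:input}(i) bounds the terms involving $\cL$ uniformly over chains. This proves (a).

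If $c<c'\le c_*$, the extra atoms of $\cM^{c'}$ are independent of $(\cL,\cM^c)$ and can be arbitrarily high. Hence $\fm(c)<\fm(c')$, and $F_c\ne F_{c'}$. The tail bound follows from \eqref{eq:oneatom}, because $\Pb(z^*>x)\sim cx^{-3}$. For $c>0$ it shows that $F_c$ has no third moment. This proves (c).
\end{proof}

\section{Removal of the small wall weights}\label{sec:small}

Fix $\eta\in(0,1]$ and an integer $n\ge1$. For $K\ge0$, define the sprinkled wall
\[
\zeta^K=\eta\zeta\,\Id_{\{\eta\zeta>2^{(K-n)/3}\}} .
\]
We say that a wall $w$, independent of $\zeta$, has property $(\mathrm P_K)$ if
\begin{equation}\tag{$\mathrm P_K$}
\E G_{w+\zeta^K}(1,2^K)\le4\cdot2^K+2^{K/3}.
\end{equation}
If $w+\eta\zeta$ is unbound, then $(\mathrm P_K)$ holds for every $K$, even without the last term.

\subsection{The contact set is small on most scales}

\begin{lem}\label{lem:penalty}
There is $A=A(\eta)<\infty$, not depending on $n$, with the following property. Let $K\ge n$, and let $w$ satisfy $(\mathrm P_K)$. Let $T$ be the contact set of a geodesic for $G_w(a,b)$, where $1\le a\le b\le2^K$ and the geodesic are functions of $(\omega,w)$. Then
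\[
\sum_{j=K-n}^Kq_j(T)\le A\,2^{K/3}.
\]
\end{lem}

\begin{proof}
Put $N=2^K$. Let $s_0=a$, and let $s_i$ be the first point of $T$ with $s_i\ge s_{i-1}+2^{K-n}$, for as long as there is one. Put $S=\{s_0<\dots<s_r\}$. Every point of $T$ lies less than $2^{K-n}$ to the right of a point of $S$, so $V_j(T)\le2V_j(S)$ for $j\ge K-n$. By Lemma~\ref{lem:cover}, it suffices to show that $\E W(S)\le C(\eta)N^{1/3}$.

Put $G_i=G_w(s_{i-1},s_i)$ and $R_i=R([s_{i-1},s_i])$. We first show that
\begin{equation}\label{eq:sumR}
\E\sum_iR_i\le C_0\big(N^{1/3}+\E W(S)\big)
\end{equation}
for an absolute constant $C_0$. For a block $B=\{l+1,\dots,l+2^k\}$, put $Y_B=R([l,l+2^k])$. For fixed $k$ these variables are independent, and $\|Y_B\|_6\le C2^{k/3}$. If $2^{k-1}<\tau_i\le2^k$, then $s_{i-1}$ and $s_i$ lie in equal or adjacent blocks $B,B'$ of level $k$, and $R_i\le Y_B+Y_{B'}$. Each block of level $k$ is used at most four times in this way. Now \eqref{eq:sumR} follows from Lemma~\ref{lem:animal}, summed over $k$, and Lemma~\ref{lem:cover}.

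Let $\Lambda=2C_0+1$ and $\kappa=1-e^{-\eta^3/\Lambda^3}$. Condition on $(\omega,w)$. With probability at least $\kappa$, some $s\in(s_{i-1},s_i]$ has $\eta\zeta_s>\Lambda\tau_i^{1/3}$. Since $\tau_i\ge2^{K-n}$, this weight is present in $\zeta^K$. The best path through $(s,s)$ then has weight at least $4\tau_i-2R_i+\Lambda\tau_i^{1/3}$. In any case the original route is available. Hence
\begin{align*}
\E\big[G_{w+\zeta^K}(s_{i-1},s_i)\,\big|\,\omega,w\big]
&\ge G_i+\kappa\big(4\tau_i+\Lambda\tau_i^{1/3}-2R_i-G_i\big)_+\\
&\ge(1-\kappa)G_i+\kappa\big(4\tau_i+\Lambda\tau_i^{1/3}-2R_i\big).
\end{align*}
The $s_i$ lie on one geodesic, so $\sum_iG_i=G_w(s_0,s_r)\ge L(s_0,s_r)$. Sum over $i$, and add $L(1,s_0)$ and $L(s_r,N)$. We obtain
\[
\E G_{w+\zeta^K}(1,N)\ge4(N-1)-3\E R([1,N])+\kappa\Big(\Lambda\E W(S)-2\E\sum_iR_i\Big).
\]
By \eqref{eq:sumR}, the bracket is at least $\E W(S)-2C_0N^{1/3}$. Now use $(\mathrm P_K)$ and Lemma~\ref{lem:R}.
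\end{proof}

\subsection{Contraction}

For an integer $m\ge0$, let $w^{(m)}=w\Id_{\{w>2^{m/3}\}}$. For an integer interval $I$, define the largest gain from the small weights by
\[
Y_m(I)=\max_{a\le b\text{ in }I}\Big\{w_a+G_w(a,b)-w^{(m)}_a-G_{w^{(m)}}(a,b)\Big\}.
\]
It is nonnegative, bounded and increasing in $I$, and $Y_m(\{s\})\le2^{m/3}$. It depends only on the weights at sites $(i,j)$ with $i,j\in I$. Its values on disjoint intervals are therefore independent.

Suppose the contact set of a path is covered by disjoint intervals $I_1,\dots,I_r$. For each $i$, replace the part between the first and last contacts in $I_i$ by a $w^{(m)}$-geodesic. Counting the starting vertex in both weights, we get
\begin{equation}\label{eq:replace}
w\text{-weight of the old path}\ \le\ w^{(m)}\text{-weight of the new path}+\sum_{i=1}^rY_m(I_i).
\end{equation}
In particular, $Y_m$ is subadditive over partitions of an interval into subintervals. Also $G_w(u;v)-G_{w^{(m)}}(u;v)\le Y_m(I)$ whenever all diagonal sites between $u$ and $v$ have index in $I$.

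\begin{prop}\label{prop:contract}
For each $\eta\in(0,1]$ there is $n=n(\eta)$ with the following property. If $0\le m\le K$ and $w$ satisfies $(\mathrm P_k)$ for all $m\le k\le K$, then
\[
\E Y_m([1,2^K])\le C\,2^{K/3}\,2^{-(K-m)/n}.
\]
\end{prop}

\begin{proof}
We first compare moments. Let $Y=Y_m([1,l])$ and $t=64\E Y$, so that $\Pb(Y>t)\le2^{-6}$. Let $\nu$ be the first $s$ with $Y_m([1,s])>t$. Subadditivity gives
\[
Y\le t+2^{m/3}+\Id_{\{\nu<l\}}Y_m([\nu+1,l]).
\]
The event $\{\nu=s\}$ is independent of $Y_m([s+1,l])$, which is stochastically smaller than $Y$. So the last term has $L^6$ norm at most $\frac12\|Y\|_6$, and
\begin{equation}\label{eq:HJ}
\|Y\|_6\le128\big(\E Y+2^{m/3}\big).
\end{equation}

Put $y_k=2^{-k/3}\big(\E Y_m([1,2^k])+2^{m/3}\big)$. Since $G_{w^{(m)}}\ge L$, inequality \eqref{eq:apriori} and $(\mathrm P_k)$ give $y_k\le C$ for $m\le k\le K$.

Suppose that $K\ge m+n$. Choose $a,b$ attaining the maximum in $Y_m([1,2^K])$, and let $T$ be the contact set of a geodesic for $G_w(a,b)$. By \eqref{eq:replace}, for every level $k$, the variable $Y_m([1,2^K])$ is at most the sum of $Y_m(B)$ over the blocks $B$ of level $k$ that meet $T$. Lemma~\ref{lem:animal} and \eqref{eq:HJ} give
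\[
\E Y_m([1,2^K])\le256\,y_k\sum_{j=k}^K2^{-(j-k)/12}q_j(T).
\]
Average this over $K-n\le k<K$, and apply Lemma~\ref{lem:penalty}. Since also $2^{(m-K)/3}\le2^{-n/3}y_{K-n}$, we obtain
\[
y_K\le\Big(\frac{CA(\eta)}n+2^{-n/3}\Big)\max_{K-n\le k<K}y_k .
\]
Choose $n$ so that the prefactor is at most $\frac12$. The same inequality holds with $K$ replaced by any $K'\in[m+n,K]$. Hence $y_K\le C2^{-\lfloor(K-m)/n\rfloor}$.
\end{proof}

From now on, $n=n(\eta)$ whenever $\eta$ is given.

\subsection{Convergence}

\begin{prop}\label{prop:conv}
Suppose that $w+\eta\zeta$ is unbound for some $\eta\in(0,1]$. Suppose that, along some sequence of $N$, we have $N\Pb(w_0>z\sigma_N)\to\Pi(z,\infty)$ at all continuity points. Then $\cG^N_w\Rightarrow\cM^\Pi$ along that sequence.
\end{prop}

\begin{proof}
Fix a time window $[-T,T]$ and a small continuity point $\delta>0$. Put $v^N=w\Id_{\{w>\delta\sigma_N\}}$. Let $m$ and $K$ be the least integers with $2^{m/3}\ge\delta\sigma_N$ and $2^K\ge2TN+2$. Then $w^{(m)}\le v^N$. Property $(\mathrm P_k)$ holds for every $k$. By \eqref{eq:replace} and Proposition~\ref{prop:contract}, for all large $N$,
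\begin{equation}\label{eq:approx}
\E\sup\big(\cG^N_w-\cG^N_{v^N}\big)\le C(T)\,\delta^{3/n}.
\end{equation}
Here the supremum is over all endpoints in the window that can be joined by a path, and the difference is nonnegative.

By Lemma~\ref{lem:R}, the walls $v^N$ satisfy the hypotheses of Lemma~\ref{lem:coarse}. Thus $\cG^N_{v^N}\Rightarrow\cM^{\Pi^\delta}$. Apply that lemma jointly at two levels $\delta'<\delta$, use \eqref{eq:approx} and Fatou's lemma, and let $\delta'\downarrow0$. This shows that, at fixed times, the supremum of $\cM^\Pi-\cM^{\Pi^\delta}$ over any compact set of $(x,y)$ has mean at most $C(T)\delta^{3/n}$. Letting $N\to\infty$ and then $\delta\downarrow0$ completes the proof.
\end{proof}

The hypothesis of Proposition~\ref{prop:conv} will be checked by convexity. If $(1+\varepsilon)w$ is unbound, then so is
\begin{equation}\label{eq:slack}
w+\frac{\varepsilon\eta_1}{1+\varepsilon}\,\zeta=\frac1{1+\varepsilon}\,(1+\varepsilon)w+\frac\varepsilon{1+\varepsilon}\,\eta_1\zeta .
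\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Lemma~\ref{lem:R} gives $N\Pb(w_0>z\sigma_N)\le Cz^{-3}$. Helly's theorem provides the subsequence and the measure $\Pi$. Now apply \eqref{eq:slack} and Proposition~\ref{prop:conv}.
\end{proof}

\section{Domains of attraction}\label{sec:crit}

\subsection{A finite-size criterion}

The next proposition transfers the inequality $\fm(c_*)\le0$ from the continuum to the lattice.

\begin{prop}\label{prop:criterion}
Let $\bar w$ be a wall with tail constant $c$, and let $\eta\in(0,1]$ satisfy $c+\eta^3/16\le c_*$. There are integers $K_0\ge n'\ge1$ with the following property. If $w\le\bar w$ is a wall, $K\ge K_0$, and $(\mathrm P_k)$ holds for all $K-n'\le k<K$, then $w$ is unbound.
\end{prop}

\begin{proof}
It suffices to show that $(\mathrm P_K)$ holds. Indeed, $(\mathrm P_k)$ then holds for all larger $k$ by induction, and this implies $g(w)=4$.

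Put $N=2^K$ and $m=K-n'$, with $n'>n$ to be chosen. Apply Proposition~\ref{prop:contract} to the two halves of $[1,N]$. This gives $\E Y_m([1,N])\le CN^{1/3}2^{-n'/n}$.

Let $J$ be the number of sites in $[1,N]$ where $\zeta^K>0$. It is independent of $(\omega,w)$, and $\E J\le2^n$. Cut a geodesic for $w+\zeta^K$ at those of these sites that it visits. There are at most $J+1$ pieces, so
\[
G_{w+\zeta^K}(1,N)\le G_{w^{(m)}+\zeta^K}(1,N)+(J+1)\,Y_m([1,N]).
\]
Choose $n'$, depending only on $\eta$, so that the last term has mean at most $\frac12N^{1/3}$.

We have $w^{(m)}\le\bar w^{(m)}$. With $n'$ fixed, the walls $\bar w^{(K-n')}+\zeta^K$ satisfy the hypotheses of Lemma~\ref{lem:coarse} along $N=2^K$. Their limiting measure $\Pi$ is at most $\Pi_c+\Pi_{\eta^3/16}\le\Pi_{c_*}$. Hence $\E\cM^\Pi(0,0;0,1)\le\fm(c_*)\le0$. It follows that
\[
\E G_{\bar w^{(m)}+\zeta^K}(1,N)\le4N+\tfrac12N^{1/3}
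\]
for all $K\ge K_0$, where $K_0$ depends only on $\bar w$ and $\eta$. This proves $(\mathrm P_K)$.
\end{proof}

\subsection{Proofs of the limit theorems}

\begin{proof}[Proof of Theorem~\ref{thm:attract}]
Every $w^\theta$ has tail constant $c$, so (a) follows from Lemma~\ref{lem:nec}. Assume from now on that $c<c_*$.

\emph{The critical point is finite.} The path that touches every diagonal site gives $g(w)\ge1+\E w_0$. Hence $\theta_c<\infty$. Choose $\varepsilon>0$ and $\eta\le\eta_1$ with $(1+\varepsilon)^3c+\eta^3/16\le c_*$. Since $\eta\zeta$ is unbound,
\[
\E G_{(1+\varepsilon)w^\theta+\zeta^k}(1,2^k)\le4\cdot2^k+(1+\varepsilon)2^k\,\E w^\theta_0 .
\]
As $\theta\to-\infty$, we have $\E w^\theta_0\to0$. So for any finite range of $k$, the wall $(1+\varepsilon)w^\theta$ satisfies $(\mathrm P_k)$ once $\theta$ is negative enough. By Proposition~\ref{prop:criterion}, with $\bar w=(1+\varepsilon)w^0$, it is then unbound. In particular $\theta_c>-\infty$. By continuity of $g$, the wall $w^{\theta_c}$ is unbound.

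\emph{Convergence below the critical point.} Let $\theta<\theta_c$. Choose $\theta_0<\theta$ such that $(1+\varepsilon)w^{\theta_0}$ is unbound. By \eqref{eq:slack}, the wall $w^{\theta_0}+\eta'\zeta$ is unbound for some $\eta'\in(0,1]$. Write $\theta=\lambda\theta_c+(1-\lambda)\theta_0$ with $0<\lambda<1$. Then
\[
w^\theta+(1-\lambda)\eta'\zeta\le\lambda w^{\theta_c}+(1-\lambda)(w^{\theta_0}+\eta'\zeta).
\]
By convexity of $g$, the left side is unbound. Proposition~\ref{prop:conv} now proves (b).

\emph{The critical point.} Let $w=w^{\theta_c}$. Boundedness in $L^2$ follows from \eqref{eq:weak3} and $G_w\ge L$. By Lemma~\ref{lem:coarse}, every limit point dominates $\cM^{\Pi_c^\delta}(0,0;0,1)$ for each $\delta$, and hence dominates $F_c$. For $c>0$ it therefore has no third moment.

Suppose, for a contradiction, that $\cG^N_w(0,0;0,1)$ converges in law to $F_c$. Then its mean converges to $\fm(c)$. Put $v=w\Id_{\{w>\delta\sigma_N\}}$ and
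\[
\Delta_N(\delta)=\sigma_N^{-1}\max_{\ell\le N}\E\big[G_w(0,\ell)-G_v(0,\ell)\big].
\]
For $\ell<\delta^{3/2}N$, the expectation is at most $\E[G_w(0,\ell)-L(0,\ell)]\le C\ell^{1/3}$. For larger $\ell$, we have $v\ge w\Id_{\{w>\sqrt\delta\sigma_\ell\}}$, and Lemma~\ref{lem:coarse} applies. Thus
\[
\limsup_{N\to\infty}\Delta_N(\delta)\le C\sqrt\delta+\fm(c)-\E\cM^{\Pi_c^{\sqrt\delta}}(0,0;0,1),
\]
and the right side tends to zero with $\delta$.

Take $N=2^K$, and let $J$ be as in the proof of Proposition~\ref{prop:criterion}. Cut a geodesic for $w+\zeta^K$ at the sprinkled sites that it visits. The endpoints of each piece are among at most $J+2$ sites, and these sites are independent of $(\omega,w)$. Hence
\[
\E G_{w+\zeta^K}(1,N)\le\E G_{v+\zeta^K}(1,N)+\E[(J+2)^2]\,\Delta_N(\delta)\,\sigma_N .
\]
The first term on the right is at most $4N+o(N^{1/3})$, by Lemma~\ref{lem:coarse} and $\fm(c_*)\le0$. The factor $\E[(J+2)^2]$ is bounded in $K$. Taking $\delta$ small, we see that $w$ satisfies $(\mathrm P_K)$ with strict inequality for all large $K$.

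Finitely many strict inequalities persist when $\theta$ is increased slightly. Proposition~\ref{prop:criterion}, with $\bar w=w^{\theta_c+1}$, then shows that $w^\theta$ is unbound for some $\theta>\theta_c$. This contradiction proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
We first show how to raise a tail constant at small cost. Suppose that $v$ has tail constant $c$, that $(1+\varepsilon)v$ is unbound for some $\varepsilon>0$, and that $c<c'<c_*$. Let $\zeta'$ be an independent copy of $\zeta$, let $b^3=16(c'-c)$, and put
\[
v'=v+b\zeta'\Id_{\{\zeta'>M\}} .
\]
Both $v'$ and $\bar w=v+b\zeta'$ have tail constant $c'$. By \eqref{eq:slack}, we can choose $\eta$ so that $v+\eta\zeta$ is unbound and $c'+\eta^3/16\le c_*$. Then $v$ satisfies every $(\mathrm P_k)$ strictly. As $M\to\infty$, we have $\E(v'_0-v_0)\to0$. So for large $M$, Proposition~\ref{prop:criterion} shows that $v'$ is unbound.

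Choose strictly monotone sequences $\varepsilon_k\downarrow0$ and $c_k\uparrow c_*$, with $\varepsilon_0=1$, $c_0=0$ and $(1+\varepsilon_k)^3c_k<c_*$. Start with $w^{[0]}=0$, and apply the construction above repeatedly to $v=(1+\varepsilon_{k+1})w^{[k]}$. We obtain increasing walls $w^{[k]}$ with tail constants $c_k$, such that $(1+\varepsilon_k)w^{[k]}$ is unbound and
\[
\E\big(w_0^{[k+1]}-w_0^{[k]}\big)\le2^{-k-2}\varphi(\varepsilon_{k+1}).
\]
Their limit $w$ is unbound, by continuity of $g$. It has finite variance by Lemma~\ref{lem:R}.

If $\theta>1$, then $\theta^3c_k>c_*$ for large $k$. So $\theta w\ge\theta w^{[k]}$ is bound, by Lemma~\ref{lem:nec}. If $\varepsilon_{k+1}<\theta-1\le\varepsilon_k$, then $\theta w^{[k]}$ is unbound, and
\[
g(\theta w)-4\le2\,\E\big(w_0-w_0^{[k]}\big)\le\varphi(\varepsilon_{k+1})\le\varphi(\theta-1).\qedhere
\]
\end{proof}

\section{Stationary measures}\label{sec:stat}

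Fix $0<c\le c_*$. Write $\cM=\cM^c$ and $H_T(x)=\cM(0,-T;x,0)-\cM(0,-T;0,0)$.

\begin{lem}\label{lem:mono}
For fixed $0<T<T'$, almost surely $H_T\le H_{T'}$.
\end{lem}

\begin{proof}
Let $a'<a<b\le i$. A path in $\mathbb H$ from $(a',a')$ to $(b,b)$ must meet every path in $\mathbb H$ from $(a,a)$ to $(i,b)$. Exchanging their ends gives, for any wall $v$,
\[
G_v((a',a');(i,b))+G_v(a,b)\ge G_v(a',b)+G_v((a,a);(i,b)).
\]
By Lemma~\ref{lem:coarse}, this inequality passes to $\cM^{\Pi_c^\delta}$. Let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
By Lemma~\ref{lem:mono}, the increasing limit $H$ exists. It is almost surely the same along any deterministic sequence $T\to\infty$. It depends only on negative times. For $t>0$, identity \eqref{eq:comp} gives
\[
h_T(x,t):=\cM(0,-T;x,t)-\cM(0,-T;0,0)=\sup_{y\ge0}\{H_T(y)+\cM(y,0;x,t)\}\ \uparrow\ h(x,t).
\]
By scaling, $\E h_T(0,t)=\fm(c)\big((T+t)^{1/3}-T^{1/3}\big)\le0$. Also $h_T(0,t)\ge\cL(0,0;0,t)$, which is integrable. Hence $h(0,t)<\infty$ almost surely, and so $H(y)\le h(0,t)-\cL(y,0;0,t)<\infty$ for all $y$.

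The process $h_T(\cdot,t)-h_T(0,t)$ has the law of $H_{T+t}$. Letting $T\to\infty$ proves stationarity. Self-similarity follows from \eqref{eq:scale} in the same way.

It remains to bound the lower tail. For $t>-1$, let
\[
B(x,t)=\lim_{T\to\infty}\big[\cM(0,-T;x,t)-\cM(0,-T;0,-1)\big],
\]
so that $H(1)=B(1,0)-B(0,0)$. For $0<s<1$, consider the three variables
\[
B(1,0)-B(0,-s),\qquad-\cM(0,-s;0,0),\qquad\cM(0,-s;1,0)+1/s .
\]
The first is $H(1)$ plus a variable with the law of $s^{1/3}h(0,1)$. The other two are bounded above, uniformly in $s$, by an almost surely finite variable; this follows from Theorem~\ref{thm:fixed}(a) and Proposition~\ref{prop:input}(i). So there is a constant $\Lambda$ such that, for every $s$, all three are at most $\Lambda$ with probability at least $3/4$.

Adding an atom $(-s,z)$ to $\cP$ replaces $B(x,0)$ by
\[
\max\big\{B(x,0),\ B(0,-s)+z+\cM(0,-s;x,0)\big\}.
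\]
On the event just described, the new value of $H(1)$ is at most $2\Lambda-\min(z,1/s)$.

Put $y'=y+2\Lambda$, and let $D=(-1/y',0)\times(y',\infty)$. This set has intensity $d=c(y')^{-4}$. Apply the Mecke formula to the event that $\cP$ has exactly one atom in $D$ and $H(1)\le-y$. We obtain
\[
\Pb(H(1)\le-y)\ge\big(\tfrac34-d\big)d .
\]
For large $y$, this is at least $\frac c2y^{-4}$.
\end{proof}

\end{document}
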